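\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{dummy}{dummy}[section]
\newtheorem{definition}[dummy]{Definition}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{example}[dummy]{Example}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\DD{\mathcal D}
\def\FF{\mathcal F}
\def\OO{\mathcal O}
\def\pt{\mathrm{pt}}
\def\wt{\widetilde}
\def\rat{\dashrightarrow}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}

\title{Fixed divisors as stable birational invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group acting on a rationally connected complex variety of any dimension, we prove that the fixed divisors of positive geometric genus are stable birational invariants of the action. They are determined up to dominant rational maps in both directions, and up to birational equivalence when they are of general type. This extends the Bogomolov--Prokhorov obstruction to all dimensions and turns it into an invariant with moduli. We deduce that, with one possible family of exceptions, stable conjugacy coincides with conjugacy for all finite subgroups of the plane Cremona group in which some element fixes a curve of genus at least two.
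\end{abstract}

\maketitle

\section{Introduction}

Consider a faithful action of a finite group $G$ on a smooth projective complex variety $M$ of dimension $n\ge 2$. We call a prime divisor $D\subset M$ \emph{fixed} if the subgroup $I_D\subset G$ acting trivially on $D$ is non-trivial. Two actions, on $M$ and $M'$, are \emph{stably $G$-birational} if there is an equivariant birational map
\begin{equation}\label{eq-F}
F\colon M\times\P^a\rat M'\times\P^b,
\end{equation}
where $G$ acts trivially on the projective spaces. An action is \emph{stably linearizable} if it is stably $G$-birational to the projectivization of a representation. We ask how much the stable class of an action remembers about its fixed divisors.

\medskip

A divisor which is not uniruled cannot be contracted by a birational map of smooth projective varieties. Non-uniruled fixed divisors are therefore birational invariants \cite{P1,P3}, and the classification of cyclic subgroups of the Cremona group $\Cr_2$ rests on them \cite{BB,dF,Bl}. This argument is lost after multiplication by $\P^1$, which makes every fixed divisor uniruled.

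Bogomolov and Prokhorov discovered that something survives. For a group of prime order acting on a rational surface, the stable invariant $H^1(G,\mathrm{Pic}(M))$ determines the genus of the fixed curve \cite{BP}. Shinder explained this by identifying the invariant with the first cohomology of the fixed curves modulo $|G|$ \cite{Sh}, and Kresch and Tschinkel treated arbitrary finite groups \cite{KT1}. Other stable invariants are surveyed in \cite{KT2}. The group $H^1(G,\mathrm{Pic}(M))$ is constant in families of rational $G$-varieties, so it cannot see the moduli of the fixed locus. Prokhorov's survey \cite{P3} records stable conjugacy as unknown already for plane involutions with non-isomorphic fixed curves of the same genus.

\medskip

We show that the divisors themselves survive, for all finite groups and in all dimensions. Let $\FF(M)$ be the set of fixed divisors $D\subset M$ with $p_g(D)=h^0(D,K_D)>0$.

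\begin{theorem}\label{main-thm}
Assume that $H^0(M,\Omega^{n-1}_M)=0$, for example that $M$ is rationally connected. Let $M'$ be stably $G$-birational to $M$.
\begin{enumerate}
\item If $\FF(M)\ne\emptyset$, then $\dim M'\ge n$, and the action on $M$ is not stably linearizable.
\item If $\dim M'=n$, there are equivariant rational maps $\Psi\colon M\rat M'$ and $\Psi'\colon M'\rat M$ which induce mutually inverse bijections $D\leftrightarrow D'$ between $\FF(M)$ and $\FF(M')$. We have $I_D=I_{D'}$, and the restrictions
\[
\Psi\colon D\rat D',\qquad \Psi'\colon D'\rat D
\]
are dominant, of degrees prime to $|I_D|$.
\end{enumerate}
In case (2) the canonical rings of $D$ and $D'$ are isomorphic. If $D$ is of general type, then $\Psi\colon D\rat D'$ is birational.
\end{theorem}

\begin{example}\label{ex-dJ}
Let $f(x_1,\dots,x_{n-1})$ be a polynomial of degree $2d>2n$ defining a smooth hypersurface in $\P^{n-1}$. Consider the de Jonqui\`eres involution
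\[
\iota_f\colon (x,u)\mapsto (x,f(x)/u)
\]
in $\Cr_n$. Regularize it on a smooth projective variety containing $\{f\neq0\}\times\P^1$. The boundary divisors are ruled. Thus $\FF$ consists of one divisor, birational to the double cover $D_f\to\P^{n-1}$ branched along the hypersurface.

The canonical class of $D_f$ is the pull-back of $\OO(d-n)$, so it is ample. The canonical map is the double cover followed by a Veronese embedding. By Theorem \ref{main-thm}, if two such involutions are stably conjugate, then their hypersurfaces are projectively equivalent, and so the involutions are conjugate. Moreover $\iota_f$ is not stably conjugate to any element of $\Cr_{n-1}$. Hence each dimension contributes new stable conjugacy classes, with arbitrarily many moduli.
\end{example}

For surfaces we can recover the whole group from the maps of Theorem \ref{main-thm}. Two finite subgroups of $\Cr_2$ are \emph{stably conjugate} if, under some isomorphism between them, their regularizations are stably birational.

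\begin{theorem}\label{thm-plane}
Let $G\subset\Cr_2$ be a finite subgroup containing a non-trivial element which fixes pointwise a curve of genus $g\ge2$. If $g=2$, assume that $G$ contains no Klein four-group whose involutions fix curves of genera $1$, $1$ and $2$. Then every subgroup of $\Cr_2$ which is stably conjugate to $G$ is conjugate to $G$.
\end{theorem}

Some hypothesis is necessary, since $\Cr_2$ has stably linearizable subgroups which are not linearizable \cite{LPR,TZ}. When two commuting elements have fixed divisors, we can do without holomorphic forms, and without any assumption on $M$.

\begin{theorem}\label{thm-two}
Let $p$ be a prime, and let a subgroup $A\simeq(\Z/p)^2$ of $G$ preserve two non-uniruled fixed divisors $D_1,D_2\subset M$. Assume that $A\cap I_{D_1}$ and $A\cap I_{D_2}$ are distinct subgroups of order $p$. Then the action is not stably linearizable, and every $M'$ stably $G$-birational to $M$ has dimension at least $n$. If $\dim M'=n$, then $M'$ has fixed divisors $D_k'$ with $I_{D_k'}=I_{D_k}$ and dominant maps $D_k\rat D_k'\rat D_k$ of degrees prime to $p$.
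\end{theorem}

This applies to the group generated by $(x,u)\mapsto(x,\pm f(x)/u)$ for any non-square $f$ such that $u^2=f(x)$ is not uniruled.

\begin{remark}
We do not know whether Theorem \ref{main-thm} holds for all non-uniruled fixed divisors, nor whether the family excluded in Theorem \ref{thm-plane} is a true exception. Our invariants vanish on Prokhorov's conic bundles with binary dihedral action \cite{P2}, whose fixed curves are all rational. So we do not settle their stable linearizability; the first member of that series is treated in \cite{TZ}.
\end{remark}

The proofs use an equivariant form of Manin's $R$-equivalence \cite{Ma}. In Sections \ref{sec-R} and \ref{sec-pers} we reduce Theorems \ref{main-thm} and \ref{thm-two} to one statement: equivariant rational curves cannot move the generic point of $D$ to a non-generic point. In Section \ref{sec-res} we prove this statement using the residue theorem on such a curve. The residues away from the two fixed points of the curve come in groups of $p$ equal terms, and this gives a congruence between morphisms of integral Hodge structures. In Section \ref{sec-deg} we replace residues by degrees. Theorem \ref{thm-plane} is proved in Sections \ref{sec-dp} and \ref{sec-conic}.

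\subsection*{Notation}

Varieties are complex and irreducible, unless said otherwise. The letters $M$ and $M'$ denote smooth projective varieties with faithful $G$-actions. The fixed locus of a subgroup is a disjoint union of smooth subvarieties; in particular fixed divisors are smooth. We write $H^i(Y)$ for $H^i(Y,\Z)$ modulo torsion. Resolutions of singularities and of rational maps are chosen equivariantly.

\section{Equivariant $R$-equivalence}\label{sec-R}

Let $A$ be a finite abelian group acting, not necessarily faithfully, on smooth projective varieties $S$ and $W$. A \emph{homotopy} is an equivariant rational map
\[
\Phi\colon S\times\P^1\rat W,
\]
where $A$ multiplies the coordinate $s$ on $\P^1$ by some character, possibly trivial. The indeterminacy locus has codimension at least two, so $\Phi$ is a morphism on $U\times\P^1$ for a dense open $U\subset S$. Restricting to $s=0$ and $s=\infty$ gives equivariant maps $\Phi_0,\Phi_\infty\colon S\rat W$.

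\begin{definition}
Let $R_A(S,W)$ be the set of equivariant rational maps $S\rat W$ modulo the equivalence relation generated by $\Phi_0\sim\Phi_\infty$ for all homotopies $\Phi$.
\end{definition}

This set is covariant for equivariant morphisms of $W$, and contravariant for dominant equivariant rational maps of $S$. The next lemma combines the proof of the birational invariance of $R$-equivalence by Colliot-Th\'el\`ene and Sansuc \cite{CTS} with the lifting of fixed points of abelian groups, for which see the appendix by Koll\'ar and Szab\'o to \cite{RY}.

\begin{lemma}\label{lem-inv}
Let $q\colon W'\to W$ be an equivariant morphism of smooth projective varieties. If $q$ is the projectivization of an equivariant vector bundle, or if $q$ is birational, then $q_*\colon R_A(S,W')\to R_A(S,W)$ is bijective.
\end{lemma}

\begin{proof}
First let $q$ be a projective bundle or the blow up of a smooth invariant center. In both cases there are an invariant closed $Z\subset W$ and an equivariant vector bundle $E$ on $Z$ such that $q^{-1}(Z)=\P(E)$ and $q$ is an isomorphism over $W\setminus Z$.

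Let $\phi\colon Y\rat W$ be equivariant, where $Y$ is $S$ or $S\times\P^1$. If $\phi$ does not land in $Z$, it has a unique lift to $W'$. Otherwise its equivariant lifts are the $A$-invariant lines in the $\C(Y)$-vector space of rational sections of $\phi^*E$. Every non-zero invariant subspace of this space is a complex representation of $A$, and so contains an eigenvector. Hence an equivariant lift always exists, and every equivariant lift is spanned by an eigenvector. For $Y=S$, two distinct lifts spanned by eigenvectors $v_0,v_1$ are joined by the homotopy $[v_0+sv_1]$.

Thus maps and homotopies lift, and all lifts of a given map $S\rat W$ are equivalent. This says that $q_*$ is bijective.

For a general birational morphism we use equivariant weak factorization \cite[Theorem 0.3.1]{AKMW}, \cite{AT}. It connects $W'$ to $W$ by blow ups and blow downs with smooth invariant centers, through smooth projective varieties whose birational maps to $W$ are morphisms. The claim follows from the first case.
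\end{proof}

Now fix a map $F$ as in \eqref{eq-F}. Let $W$ be a resolution of its graph which is an isomorphism over the smooth locus of the graph. Then $W$ is isomorphic to $M\times\P^a$ over the domain of definition of $F$, and to $M'\times\P^b$ over that of $F^{-1}$. For an abelian subgroup $A\subset G$, Lemma \ref{lem-inv} gives bijections
\[
F_*\colon R_A(S,M)\xleftarrow{\ \sim\ }R_A(S,W)\xrightarrow{\ \sim\ }R_A(S,M'),
\]
compatible with dominant equivariant rational maps of $S$.

There are finitely many fixed divisors $D\subset M$. For a general $z\in\P^a$, the map $F$ is defined at the generic points of $M\times\{z\}$ and of every $D\times\{z\}$. We choose such a $z$ and put
\[
\Psi\colon M\rat M',\qquad \Psi(x)=\mathrm{pr}_{M'}F(x,z).
\]
This map is $G$-equivariant. If $A$ preserves $D$ and $i_D\colon D\to M$ is the inclusion, then
\begin{equation}\label{eq-Psi}
F_*[i_D]=[\Psi|_D].
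\end{equation}
We define $\Psi'\colon M'\rat M$ in the same way from $F^{-1}$.

\section{Persistent divisors}\label{sec-pers}

\begin{definition}
A fixed divisor $D\subset M$ is \emph{persistent at a prime $p$} if there is an abelian subgroup $A\subset G$ preserving $D$ such that every representative of $[i_D]\in R_A(D,M)$ is a dominant self-map of $D$ of degree prime to $p$.
\end{definition}

\begin{theorem}\label{thm-pers}
Let $D\subset M$ be persistent at $p$. Then the action on $M$ is not stably linearizable, and $\dim M'\ge n$ for every map \eqref{eq-F}. If $\dim M'=n$, then $\Psi$ maps $D$ dominantly to a fixed divisor $D'\subset M'$ with $I_{D'}=I_D$, and $\Psi'$ maps $D'$ dominantly to $D$. Both maps have degree prime to $p$.
\end{theorem}

\begin{proof}
For a representation $V$, Lemma \ref{lem-inv} applied to $\P(V)\to\pt$ shows that $R_A(S,\P(V))$ has exactly one element. If the action on $M$ were stably linearizable, the same would hold for $R_A(S,M)$. Taking $S=\pt$ we would find an $A$-fixed point of $M$. Taking $S=D$ we would find that $i_D$ is equivalent to a constant map, which contradicts persistence.

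Let $D'\subset M'$ be the closure of $\Psi(D)$, and let $j\colon S\to M'$ be a resolution of $D'$. Write $\Psi|_D=j\circ\psi$, with $\psi\colon D\rat S$ dominant. Choose a representative $\psi'\colon S\rat M$ of $F_*^{-1}[j]$. By \eqref{eq-Psi},
\[
F_*[\psi'\circ\psi]=[j\circ\psi]=F_*[i_D].
\]
So $\psi'\circ\psi$ is a dominant self-map of $D$ of degree prime to $p$. In particular $\dim D'=n-1$. The group $I_D$ acts trivially on $D'$ and faithfully on $M'$, hence $\dim M'\ge n$.

If $\dim M'=n$, then $D'$ is a fixed divisor. By \eqref{eq-Psi} for $F^{-1}$ we may take $S=D'$ and $\psi'=\Psi'|_{D'}$. This proves the claims about the two maps, and their equivariance gives $I_D\subset I_{D'}\subset I_D$.
\end{proof}

\section{Residues modulo $p$}\label{sec-res}

Let $H=\langle\sigma\rangle\subset G$ have prime order $p$, and let $\zeta$ be a primitive $p$-th root of unity. Let $\DD=\bigsqcup D_j$ be the union of the components of $M^H$ of codimension one. The element $\sigma$ acts on the normal bundle of $D_j$ by $\zeta^{c_j}$, with $c_j\in(\Z/p)^*$. In this section $H$ acts trivially on $S$.

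\begin{lemma}\label{lem-contact}
Let $\Phi\colon S\times\P^1\rat M$ be a homotopy which does not land in $M^H$, with $\sigma$ acting by $s\mapsto\zeta^ws$. Let $e_0$ and $e_\infty$ be the multiplicities of $\Phi^*\DD$ along $S\times\{0\}$ and $S\times\{\infty\}$. If $\Phi_0$ lands in $D_j$, then $we_0\equiv c_j \pmod p$. If $\Phi_\infty$ lands in $D_j$, then $we_\infty\equiv -c_j\pmod p$.
\end{lemma}

\begin{proof}
At a general point of $S\times\{0\}$, the leading term of $\Phi$ in the direction normal to $D_j$ is a non-zero equivariant linear map from $(T_0\P^1)^{\otimes e_0}$ to the normal line. Compare the characters. At $\infty$ the character of the tangent line is the inverse one.
\end{proof}

We recall that the graph of a rational map $g\colon S\rat Y$ of smooth projective varieties defines a morphism of Hodge structures $g^*\colon H^i(Y)\to H^i(S)$. If $g$ is dominant and generically finite, the graph also defines $g_*\colon H^i(S)\to H^i(Y)$. On holomorphic forms these maps are the pull-back and the trace.

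Fix $i\ge1$ and a subspace $\Lambda$ of the image of the residue map
\[
H^0(M,\Omega^{i+1}_M(\log\DD))\to H^0(\DD,\Omega^i_\DD).
\]
Let $T\subset H^i(\DD)$ be the smallest saturated Hodge substructure whose complexification contains $\Lambda$. The kernel of a morphism of Hodge structures $u\colon T\to H^i(S)$ is a saturated Hodge substructure, so
\begin{equation}\label{eq-T}
u|_\Lambda=0\quad\Longrightarrow\quad u=0.
\end{equation}

An equivariant map $\phi\colon S\rat M$ lands in a single component of $M^H$. Define
\[
\rho(\phi)\in\Hom(T,H^i(S)\otimes\Z/p)
\]
to be $c_j\,\phi^*|_T$ if this component is $D_j$, and zero if it is not a divisor.

\begin{theorem}\label{thm-res}
The homomorphism $\rho(\phi)$ depends only on the class of $\phi$ in $R_H(S,M)$.
\end{theorem}

The proof is an equivariant version of the trace argument behind Abel's theorem and Mumford's theorem on zero-cycles \cite{Gr,Mu}.

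\begin{proof}
Let $\Phi$ be a homotopy, regular on $U\times\P^1$. Suppose first that $\Phi$ lands in a component of $M^H$. If the component is not a divisor, there is nothing to prove. If it is $D_j$, then for $\omega\in\Lambda$ the holomorphic form $\Phi^*\omega$ is pulled back from $U$. Hence $\Phi_0^*\omega=\Phi_\infty^*\omega$, and \eqref{eq-T} applies.

Now suppose that $\Phi$ does not land in $M^H$. Then $\sigma$ acts by $s\mapsto\zeta^ws$ with $w\not\equiv0$. Shrink $U$ so that the support of $\Phi^*\DD$, together with $U\times\{0,\infty\}$, is finite \'etale over $U$. Let $Y$ be the part of this support outside $U\times\{0,\infty\}$. The group $H$ acts freely on $Y$ and preserves the multiplicities of $\Phi^*\DD$. It acts trivially on $U$ and on $\DD$. So each component $Y_k$ of $Y/H$ comes with a multiplicity $m_k$ and with maps
\[
\pi_k\colon Y_k\to U,\qquad g_k\colon Y_k\to\DD.
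\]

Let $\omega\in\Lambda$ be the residue of a logarithmic form $\wt\omega$. Along a component of $\Phi^*\DD$ of multiplicity $m$, the form $\Phi^*\wt\omega$ has a logarithmic pole, whose residue is $m$ times the pull-back of $\omega$. Write $\Phi^*\wt\omega=ds\wedge\alpha+\beta$, where $\alpha$ and $\beta$ do not involve $ds$. For $x\in U$, the expression $\alpha\,ds$ is a meromorphic $1$-form on $\{x\}\times\P^1$ with values in the fiber of $\Omega^i_S$ at $x$. Its poles are simple, and its residues are the values over $x$ of the residues just described. Their sum is zero. Each $H$-orbit in $Y$ contributes $p$ equal terms, so
\begin{equation}\label{eq-res}
e_0\,\Phi_0^*\omega+e_\infty\,\Phi_\infty^*\omega+p\sum_k m_k\,\pi_{k*}g_k^*\omega=0.
\end{equation}
Here the first term is omitted if $\Phi_0$ does not land in $\DD$, and similarly for the second.

Pass to smooth projective models of the $Y_k$. Each operator in \eqref{eq-res} is then induced by a morphism of integral Hodge structures $T\to H^i(S)$. By \eqref{eq-T}, the identity holds on all of $T$. Reduce it modulo $p$ and multiply by $w$. Lemma \ref{lem-contact} gives $\rho(\Phi_0)-\rho(\Phi_\infty)=0$.
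\end{proof}

\begin{lemma}\label{lem-pg}
If $H^0(M,\Omega_M^{n-1})=0$, then every $D\in\FF(M)$ is persistent at every prime $p$ dividing $|I_D|$.
\end{lemma}

\begin{proof}
Take $H\subset I_D$ of order $p$. By Serre duality and Hodge symmetry, $H^1(M,K_M)=0$. Thus the residue map $H^0(K_M+D)\to H^0(K_D)$ is surjective, and we may take $i=n-1$ and $\Lambda=H^0(D,K_D)$. Then $T$ is a non-zero saturated sublattice of $H^{n-1}(D)$, so $\rho(i_D)\ne0$.

Let $\phi$ represent $[i_D]\in R_H(D,M)$. By Theorem \ref{thm-res}, $\rho(\phi)=\rho(i_D)\neq 0$. Hence $\phi$ lands in $D$ and $\phi^*|_T\neq0$. By \eqref{eq-T}, $\phi^*$ is non-zero on forms of top degree, so $\phi\colon D\rat D$ is dominant.

The maps $\phi^*$ and $\phi_*$ preserve $\Lambda$, hence they preserve $T$. By \eqref{eq-T}, $\phi_*\phi^*=\deg\phi$ on $T$. The two maps are adjoint for the intersection form. This form is non-degenerate on $T$, because $T$ is a Hodge substructure of the primitive cohomology. Therefore
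\[
(\deg\phi)^{\rk T}=\det(\phi^*|_T)^2.
\]
Since $T$ is saturated, $\rho(\phi)=\rho(i_D)$ means that $\phi^*$ is the identity on $T/pT$. Hence $p$ does not divide $\deg\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Part (1) follows from Lemma \ref{lem-pg} and Theorem \ref{thm-pers}.

Let $\dim M'=n$. The same results attach to each $D\in\FF(M)$ a fixed divisor $D'$, with $I_{D'}=I_D$, and dominant maps $\Psi|_D$ and $\Psi'|_{D'}$. These maps do not depend on $p$, so their degrees are prime to $|I_D|$. Pull-back of pluricanonical forms is injective in both directions. Hence $\Psi^*$ is an isomorphism of canonical rings, and in particular $D'\in\FF(M')$.

Holomorphic forms are stable birational invariants, so $M'$ also has no holomorphic $(n-1)$-forms. Exchanging $M$ and $M'$, we see that $D\mapsto D'$ is a bijection. Finally, the self-map $\theta=\Psi'|_{D'}\circ\Psi|_D$ satisfies $\mathrm{vol}(K_D)\ge\deg\theta\cdot\mathrm{vol}(K_D)$. If $D$ is of general type, then $\deg\theta=1$.
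\end{proof}

Forms of lower degree give a further obstruction.

\begin{theorem}\label{thm-gysin}
If the action on $M$ is stably linearizable, then for every subgroup $H$ of prime order and every $i\ge1$ the Gysin map
\[
H^0(\DD,\Omega^i_\DD)\to H^1(M,\Omega^{i+1}_M)
\]
is injective.
\end{theorem}

\begin{proof}
The Gysin map is the boundary map of the residue sequence, so we may take $\Lambda$ to be its kernel. As in the proof of Theorem \ref{thm-pers}, each inclusion $i_{D_j}$ is equivalent to a constant map. By Theorem \ref{thm-res}, $\rho(i_{D_j})=0$ for all $j$, that is $T\subset pH^i(\DD)$. Since $T$ is saturated, $T=0$ and $\Lambda=0$.
\end{proof}

\section{Degrees modulo $p$}\label{sec-deg}

A group of rank two cannot act faithfully on a line through a character. In the language of valuations this fact is used in \cite[Proposition 3.1]{STZ} to separate $R$-equivalence classes on conic bundles. Here we use rank two to compute the degree of a homotopy in two ways.

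\begin{proof}[Proof of Theorem \ref{thm-two}]
By Theorem \ref{thm-pers} and symmetry, it suffices to show that $D_1$ is persistent at $p$. Put $H_k=A\cap I_{D_k}$ and $S=D_1$. The group $H_1$ acts trivially on $S$, and $H_2$ acts faithfully. For an $A$-equivariant map $\phi\colon S\rat M$, let $d(\phi)$ be its degree if it maps $S$ dominantly to $D_1$, and zero otherwise. We must prove that $d(\Phi_0)\equiv d(\Phi_\infty)\pmod p$ for every homotopy $\Phi$.

Suppose that $\Phi$ does not dominate $M$ and that one of the two degrees is non-zero. Then the image of $\Phi$ is dense in $D_1$. Since $D_1$ is not uniruled, $\Phi$ contracts the general curve $\{x\}\times\P^1$. So $\Phi_0=\Phi_\infty$.

Suppose that $\Phi$ dominates $M$. It is then generically finite. Resolve it to a morphism $Z\to M$ by equivariant blow ups with smooth centers. For $k=1,2$ the projection formula gives
\begin{equation}\label{eq-deg}
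\deg\Phi=\sum_E m_E\deg(E\to D_k).
\end{equation}
The sum is over the prime divisors $E\subset Z$ dominating $D_k$, and $m_E$ is the multiplicity of $E$ in the pull-back of $D_k$. No such $E$ is uniruled. So $E$ is not exceptional over $S\times\P^1$, and it dominates $S$.

The group $H_k$ acts trivially on $D_k$ and permutes the divisors $E$, preserving their contributions to \eqref{eq-deg}. An orbit of length $p$ contributes a multiple of $p$. So does an invariant $E$ on which $H_k$ acts non-trivially, because $E\to D_k$ factors through $E/H_k$. Thus modulo $p$ only the divisors fixed pointwise by $H_k$ count.

For $k=2$ there are none, since $H_2$ acts faithfully on $S$. Hence $p$ divides $\deg\Phi$. For $k=1$, note that $H_1$ acts non-trivially on $\P^1$, since $\Phi$ is dominant. The only candidates are $S\times\{0\}$ and $S\times\{\infty\}$, so
\[
e_0\,d(\Phi_0)+e_\infty\,d(\Phi_\infty)\equiv\deg\Phi\equiv0\pmod p.
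\]
Lemma \ref{lem-contact}, applied to $H_1$, gives $d(\Phi_0)\equiv d(\Phi_\infty)$.
\end{proof}

\section{Del Pezzo surfaces}\label{sec-dp}

The following lemma is classical, see \cite{dF,DI}.

\begin{lemma}\label{lem-dp}
Let $M$ be a del Pezzo surface and $C\subset M$ a curve of genus $g\ge2$. Assume that the group $I\subset\Aut(M)$ fixing $C$ pointwise is non-trivial. Then we are in one of the following cases.
\[
\begin{array}{llcc}
M & C & g & |I|\\ \hline
y^2=f_4(t_0,t_1,t_2) & \{y=0\}\subset\P^2 & 3 & 2\\
y^2=x^3+f_4(t_0,t_1)x+f_6(t_0,t_1) & \{y=0\}\subset\P(1,1,2) & 4 & 2\\
x^3=y^2-f_6(t_0,t_1) & \{x=0\}\subset\P(1,1,3) & 2 & 3
\end{array}
\]
In the first two cases $C$ is not hyperelliptic. In all cases $\Aut(M)$ preserves $C$, and for two such pairs every isomorphism $C\to C'$ extends to an isomorphism $M\to M'$.
\end{lemma}

\begin{proof}
Since $h^0(K_M+C)=g\ge2$, no anticanonical divisor contains $C$. Each element of $I$ acts on $K_M|_C$ by a scalar, and hence acts trivially on $|-K_M|$. Let $\Gamma\subset\Aut(M)$ be the normal subgroup acting trivially on $|-K_M|$.

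If $K_M^2\ge3$, then $\Gamma$ is trivial. If $K_M^2=2$, it is generated by the Geiser involution. If $K_M^2=1$, it is the automorphism group of the generic elliptic curve of the anticanonical pencil, which is cyclic of order $2$, $4$ or $6$. Its elements of order $4$ and $6$ fix no curve of genus at least two. This gives the table. It also shows that $I$ is normal in $\Aut(M)$, so that $C$ is invariant.

In the first case $C$ is canonically embedded. In the second, $\P(1,1,2)$ is the unique quadric containing the canonical curve. In the third, the weighted coordinate ring of $C$ is its canonical ring. So an isomorphism $C\to C'$ is always induced by a graded substitution taking one equation to a multiple of the other. Such a substitution lifts to the cyclic covers.
\end{proof}

\section{Conic bundles}\label{sec-conic}

Let $\pi\colon M\to B$ and $\pi'\colon M'\to B'$ be $G$-equivariant conic bundles over rational curves. We assume that $M$ and $M'$ are stably $G$-birational, and that $M$ has a fixed curve of genus at least two. By Theorem \ref{main-thm}, $\Psi$ matches the fixed curves of positive genus on $M$ and $M'$. It preserves their genera and the groups $I_C$, and it is an isomorphism on those of genus at least two.

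Put $K=\C(B)$. By Tsen's theorem the generic fiber of $\pi$ is $\P^1_K$. Thus the kernel $N$ of the action on $B$ embeds in $\PGL_2(K)$, and the determinant gives a homomorphism
\[
\delta\colon N\to K^*/K^{*2}.
\]
An element of order greater than two has distinct multipliers at its two fixed points on $\P^1_{\overline K}$. So these points are defined over $K$, the element is conjugate to $z\mapsto\lambda z$ with $\lambda\in\C$, and it lies in $\ker\delta$. For an involution $\tau\in N$, the horizontal part $C_\tau$ of its fixed locus is the smooth double cover of $B$ defined by $\sqrt{\delta(\tau)}$. It is disconnected if $\delta(\tau)=1$. Every fixed curve of positive genus is one of the $C_\tau$. We use $N'$, $\delta'$ and $C'_\tau$ for the same objects on $M'$.

Let $\Sigma\subset N\cap N'$ be the non-empty set of involutions fixing a curve of genus at least two. The hyperelliptic pencil on such a curve is unique. So for $\tau\in\Sigma$ the isomorphism $\Psi\colon C_\tau\to C_\tau'$ descends to an isomorphism $\gamma_\tau\colon B\to B'$, and
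\begin{equation}\label{eq-gamma}
\gamma_{g\tau g^{-1}}=g\circ\gamma_\tau\circ g^{-1}\qquad(g\in G).
\end{equation}
The main point is to show that all the $\gamma_\tau$ agree. For the normal forms used below compare \cite{Be}.

\begin{lemma}\label{lem-N}
We have $N=N'$. This group has order two, or is a Klein four-group, or is dihedral of order $2r$ with $r\ge3$. In the last case $\Sigma$ is the set of reflections, and in a suitable coordinate $N$ consists of the maps $z\mapsto\lambda z$ and $z\mapsto\lambda\alpha/z$, where $\lambda^r=1$ and $\alpha\in K^*$ is fixed.
\end{lemma}

\begin{proof}
Since $\delta$ is non-trivial, $N$ is not generated by elements of order greater than two. Among the finite subgroups of $\PGL_2(\overline K)$ this leaves the listed ones. In the dihedral case we diagonalize the rotations. The reflections then have the stated form, and all have determinant $\alpha$ modulo squares.

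In each case $N$ is generated by the centralizers in $N$ of the elements of $\Sigma$. By \eqref{eq-gamma} these centralizers act trivially on $B'$. Hence $N\subset N'$, and by symmetry $N=N'$.
\end{proof}

Let $\wt M\to M$ be an equivariant sequence of blow ups on which $\Psi$ is a morphism. The fibers of $\wt M\to B$ are trees of smooth rational curves. We keep the notation $C_\tau$ for strict transforms.

Let $V\subset N$ be a Klein four-group and $\nu\in V$ an involution. A faithful action of $V$ on a projective line has no fixed point, so $V/\langle\nu\rangle$ interchanges the two sheets of $C'_\nu\to B'$. Thus the $V$-fixed points of $C_\nu'$ are exactly its ramification points, and the same holds for $C_\nu$.

\begin{lemma}\label{lem-chain}
Let $V\subset N$ be a Klein four-group meeting $\Sigma$.
\begin{enumerate}
\item Let $E$ be a $V$-invariant component of a fiber of $\wt M\to B$ which contains a $V$-fixed point. Then $\Psi(E)$ lies in a fiber of $\pi'$, or $\Psi(E)=C_\nu'$ for an involution $\nu\in V$ such that $C_\nu'$ is irreducible and rational.
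\item Let $P,Q\in\wt M$ be $V$-fixed points in one fiber. Then $\pi'\Psi(P)$ and $\pi'\Psi(Q)$ are equal, or they are the two branch points of an irreducible rational curve $C_\nu'$ with $\nu\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The action of $V$ on $E$ is not faithful, so some involution $\nu\in V$ fixes $E$ pointwise. If $\Psi(E)$ is horizontal, it is a $V$-invariant rational component of $C_\nu'$. Since $V$ interchanges the sheets, it is the whole of $C_\nu'$.

(2) Join $P$ to $Q$ by the shortest chain of components in the fiber. This chain is unique. So $V$ preserves each of its components and fixes the successive points $P=P_0,P_1,\dots,P_l=Q$, where the intermediate $P_k$ are the nodes of the chain. By (1), if $\pi'\Psi(P_{k-1})\ne\pi'\Psi(P_k)$, then these are the two branch points of an irreducible rational $C_\nu'$.

There is at most one such $\nu$. Otherwise, by multiplicativity of $\delta'$, the third involution of $V$ would have at most four branch points, and $V$ would not meet $\Sigma$. The claim follows.
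\end{proof}

\begin{lemma}\label{lem-base}
Assume that $N$ is not a Klein four-group with fixed curves of genera $1,1,2$. Then all $\gamma_\tau$ are equal to one $G$-equivariant isomorphism $\gamma\colon B\to B'$, and $\gamma^*\delta'=\delta$.
\end{lemma}

\begin{proof}
Equivariance will follow from \eqref{eq-gamma}. By construction $\gamma_\tau^*\delta'(\tau)=\delta(\tau)$. So when $\Sigma$ generates $N$, it is enough to show that the $\gamma_\tau$ agree.

\smallskip
\emph{Case 1: $N$ has order two, or is dihedral with $r$ odd.} All elements of $\Sigma$ are conjugate in $N$, and \eqref{eq-gamma} applies.

\smallskip
\emph{Case 2: $N$ is dihedral with $r\ge4$ even.} Let $c\in N$ be the central involution. For $\tau\in\Sigma$ put $V_\tau=\langle\tau,c\rangle$. The curve $C_c'$ is disconnected, and the other two involutions of $V_\tau$ lie in $\Sigma$. So the second alternatives in Lemma \ref{lem-chain} do not occur for $V_\tau$.

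Let $b\in B$ be one of the common branch points of the curves $C_\tau$, $\tau\in\Sigma$. A finite group acting on a finite tree preserves a vertex or an edge. After blowing up the $G$-orbit of a node if necessary, the fiber over $b$ therefore has an $N$-invariant component $E$. The group $V_\tau$ fixes the point $P_\tau\in C_\tau$ over $b$. Hence it fixes the point $Q_\tau\in E$ closest to $P_\tau$ in the tree. By Lemma \ref{lem-chain}, $\pi'\Psi(E)$ is a point, and
\[
\gamma_\tau(b)=\pi'\Psi(P_\tau)=\pi'\Psi(Q_\tau)=\pi'\Psi(E).
\]
So the $\gamma_\tau$ agree at six or more points, and are equal.

\smallskip
\emph{Case 3: $N=\{1,\tau_1,\tau_2,\tau_3\}$.} Write $C_i$, $C_i'$, $\gamma_i$ for the objects attached to $\tau_i$, and let $\{i,j,k\}=\{1,2,3\}$. Since $\delta$ is a homomorphism, there are disjoint finite sets $A_1,A_2,A_3\subset B$ such that $C_i$ is branched exactly over $A_j\cup A_k$. Their cardinalities $a_i$ have the same parity. We number them so that $a_1\ge a_2\ge a_3$. Then $a_1+a_2\ge6$, so $\tau_3\in\Sigma$, $a_1\ge3$ and $a_1+a_3\ge4$.

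Define $A_i'$ and $a_i'$ in the same way on $B'$. Since positive genera are preserved,
\begin{equation}\label{eq-a}
a_j+a_k=a_j'+a_k'\quad\text{whenever one side is at least }4.
\end{equation}

Suppose that $C_j$ and $C_k$ have positive genus. Let $b\in A_i$, and let $P_j\in C_j$, $P_k\in C_k$ be the points over $b$. They are $N$-fixed. So $\Psi(P_j)$ lies over $A_i'\cup A_k'$, and $\Psi(P_k)$ lies over $A_i'\cup A_j'$. By Lemma \ref{lem-chain}(2) one of the following holds:
\begin{itemize}
\item[(a)] $\Psi(P_j)$ and $\Psi(P_k)$ lie over the same point of $A_i'$;
\item[(b)] $a_j'=a_k'=1$, and $\Psi(P_j)$ lies over the single point of $A_k'$.
\end{itemize}

Assume that $\tau_2\in\Sigma$, that is $a_1+a_3\ge6$, and take $i=1$. Since $\gamma_2$ is injective, (b) holds for at most one $b\in A_1$. If it does hold, then $a_2+a_3\le2$ by \eqref{eq-a}, and so $a_1\ge5$. Either way $\gamma_2$ and $\gamma_3$ agree at three points, and are equal. If also $\tau_1\in\Sigma$, then $a_2\ge3$ and (b) is impossible, so taking $i=2$ gives $\gamma_1=\gamma_3$. As $\Sigma$ generates $N$, we are done.

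Finally assume that $a_1+a_3=4$, so that $\Sigma=\{\tau_3\}$. The triple $(a_1,a_2,a_3)$ is $(3,3,1)$, $(4,2,0)$ or $(4,4,0)$. The first is excluded by hypothesis. For the other two, \eqref{eq-a} gives $a_i'=a_i$ for all $i$. Then (a) holds for every $b\in A_1$, so $\gamma_3(A_1)=A_1'$, and hence $\gamma_3(A_2)=A_2'$. A square class in $K$ is determined by its branch points, so $\gamma_3^*\delta'=\delta$.
\end{proof}

\begin{theorem}\label{thm-conic}
Under the assumption of Lemma \ref{lem-base}, the actions on $M$ and $M'$ define conjugate subgroups of $\Cr_2$.
\end{theorem}

\begin{proof}
Identify $B$ with $B'$ by $\gamma$. The two actions become embeddings
\[
\epsilon,\epsilon'\colon G\to\PGL_2(K)\rtimes\Aut(B)
\]
with the same projection to $\Aut(B)$ and the same determinant on $N$. We may conjugate each of them by $\PGL_2(K)$. Put $u_g=\epsilon'(g)\epsilon(g)^{-1}\in\PGL_2(K)$.

Let $N$ be a Klein four-group. Under either embedding, two generators of $N$ lift to anticommuting matrices whose squares are scalars representing their determinants. Rescale the lifts so that these scalars are the same for $\epsilon$ and $\epsilon'$. By the Skolem--Noether theorem we may then assume that $\epsilon=\epsilon'$ on $N$. Now $u_g$ centralizes $\epsilon(N)$, which is its own centralizer in $\PGL_2(K)$. Hence $\epsilon'(G)=\epsilon(G)$.

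In the other cases fix $\tau\in\Sigma$ and a representative $\alpha$ of $\delta(\tau)$. We may assume that both $\epsilon(\tau)$ and $\epsilon'(\tau)$ are $z\mapsto\alpha/z$, and that all rotations are diagonal. Then $\epsilon(N)=\epsilon'(N)$, and both $C_\tau$ and $C_\tau'$ are identified with the curve $z^2=\alpha$. The isomorphism $\Psi$ between them lies over the identity of $B$. It is the identity or the hyperelliptic involution, so it commutes with all automorphisms of the curve. Therefore the centralizer $G_\tau$ of $\tau$ acts on the curve in the same way through $\epsilon$ and $\epsilon'$. In other words,
\begin{equation}\label{eq-u}
u_g\text{ fixes both points }z=\pm\sqrt\alpha\qquad(g\in G_\tau).
\end{equation}

Let $N$ be dihedral. Each $u_g$ lies in the normalizer of $\epsilon(N)$ in $\PGL_2(K)$. This normalizer consists of the maps $\lambda z$ and $\lambda\alpha/z$ with $\lambda^{2r}=1$. If $r$ is odd, then $G=NG_\tau$, and \eqref{eq-u} gives $u_g\in\{1,\epsilon(\tau)\}$ for $g\in G_\tau$. If $r$ is even, the elements of the normalizer outside $\epsilon(N)$ interchange the two conjugacy classes of reflections. But $\epsilon(g)$ and $\epsilon'(g)$ both interchange these classes exactly when $g$ does, so $u_g\in\epsilon(N)$. In both cases $\epsilon'(G)=\epsilon(G)$.

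Finally let $N=\langle\tau\rangle$, so that $G_\tau=G$. Let $\mathbb T\subset\PGL_{2,K}$ be the torus fixing $\pm\sqrt\alpha$. Conjugation through $\epsilon$ gives a semilinear action on $\mathbb T$ of the group $\Gamma=G/N=\mathrm{Gal}(K/K^\Gamma)$. This action descends $\mathbb T$ to a torus $\mathbb T_0$ over $K^\Gamma$. By \eqref{eq-u}, $g\mapsto u_g$ is a $1$-cocycle of $\Gamma$ with values in $\mathbb T(K)$. Tori over the function field of a complex curve have trivial first Galois cohomology \cite[III.2]{Se}, so
\[
H^1(\Gamma,\mathbb T(K))\subset H^1(K^\Gamma,\mathbb T_0)=0.
\]
Hence $u_g=v\,\epsilon(g)v^{-1}\epsilon(g)^{-1}$ for some $v\in\mathbb T(K)$, that is $\epsilon'=v\epsilon v^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-plane}]
Every finite subgroup of $\Cr_2$ can be regularized on a del Pezzo surface or on an equivariant conic bundle \cite{Isk,DI}. Choose such models $M$ and $M'$ for two stably conjugate subgroups. Let $C\subset M$ be the given fixed curve. By Theorem \ref{main-thm}, $\Psi$ maps it isomorphically to a fixed curve $C'\subset M'$ with $I_{C'}=I_C$.

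On a conic bundle a fixed curve of genus at least two is hyperelliptic and has $|I_C|=2$. By Lemma \ref{lem-dp} this never happens on a del Pezzo surface. So the two models are of the same kind.

If they are conic bundles, the hypothesis excludes the case where $N$ is a Klein four-group with genera $1,1,2$, and we apply Theorem \ref{thm-conic}.

If they are del Pezzo surfaces, Lemma \ref{lem-dp} extends $\Psi|_C$ to an isomorphism $\theta\colon M\to M'$. For $h\in G$, the automorphisms $\theta h\theta^{-1}$ and $h$ of $M'$ agree on $C'$. The subgroup of $\Aut(M')$ fixing $C'$ pointwise has prime order, so it equals $I_{C'}\subset G$. Hence $\theta$ conjugates the first subgroup to the second.
\end{proof}

\end{document}
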